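\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\so}{\sigma^{\circ}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}

\title{Sharp intermittency fronts and traveling waves for the stochastic heat equation with time-correlated noise}
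\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We locate the intermittency front of the parabolic Anderson model in $\R^d$, taken in the Wick sense, when the Gaussian noise is correlated in time as well as in space. Under Dalang's condition and for any integrable time covariance, the front of every exponentially growing moment of real order $p>1$ is sharp. For a class of exponentially decaying time covariances, and space covariances that include white noise and the Riesz kernels, we determine the $p$th moment and the probability of a high peak at every velocity, up to a factor $1+o(1)$. It follows that the moments converge to a traveling wave with a logarithmic delay. We also show that the solution, conditioned on a high peak, converges to a random profile.
\end{abstract}

\section{Introduction}

Let $u$ solve the parabolic Anderson model
\begin{equation}\label{SHE}
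\frac{\partial u}{\partial t}=\frac12\Delta u+\lambda u\diamond\dot W,\qquad t>0,\ x\in\R^d .
\end{equation}
Here $\lambda>0$, $\diamond$ is the Wick product, and $\dot W$ is a centered Gaussian noise with covariance $\gamma(t-s)\Lambda(x-y)$. The initial condition $u_0\ge0$ is continuous, compactly supported and not identically zero.

The moments of $u$ can grow exponentially near the origin while they decay far from it. To find where one behavior turns into the other, Conus and Khoshnevisan \cite{CK} studied the sign of
\begin{equation}\label{index}
\mathscr S(\varrho)=\limsup_{t\to\infty}\frac1t\sup_{|x|\ge\varrho t}\log\EE u^p(t,x).
\end{equation}
For space-time white noise they showed that it is positive for small $\varrho$ and negative for large $\varrho$, and they asked whether a single speed separates the two cases. For the linear equation, Chen and Dalang \cite{CD} proved this when $p=2$. Huang, L\^e and Nualart \cite{HLN1} proved it for integers $p\ge2$ and noises that are white in time. The speed is then $\sqrt{2\cE_p/p}$, where $\cE_p$ is the $p$th Lyapunov exponent. Behind this formula is the fact that a noise which is white in time has the same law in every moving frame.

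Time correlations destroy that symmetry. Hu, Huang and Nualart \cite{HHN} gave upper and lower bounds for the front with a general $\gamma$. For $\gamma(t)=|t|^{-\alpha_0}$ these were improved in \cite{HLN2}. In both papers $p$ is an integer and the two bounds do not match. Non-integer moments, which determine the probability of a peak, are not accessible through the Feynman--Kac moment formula. For space-time white noise in $d=1$, their exponents and the upper tail large deviations were obtained in \cite{DT,GL}, using exact solvability.

In this paper we settle the problem of \cite{HHN} for integrable $\gamma$. Theorem \ref{thm:shape} shows that $t^{-1}\log\EE u^p(t,vt)$ converges to a concave function $L_p(v)$ for every real $p>1$, so that the front is sharp. Our main result, Theorem \ref{thm:exact}, goes beyond the exponential scale. Under Hypothesis \ref{H2}, which allows $\gamma(t)=e^{-|t|}$ with white or Riesz space covariance, $L_p(v)$ is analytic and, for all $\lambda>0$, $p>1$ and $v\in\R^d$,
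\[
\EE u^p(t,vt)\sim\frac{A\,e^{tL_p(v)}}{t^{d/2}},\qquad
\PP\big(u(t,vt)>e^{at}\big)\sim\frac{A'\,e^{-t(pa-L_p(v))}}{t^{(d+1)/2}},\qquad a=\partial_pL_p(v).
\]
This gives the position of the front up to $o(1)$, with a logarithmic delay reminiscent of Bramson's \cite{Bra} (Corollary \ref{cor:wave}). Theorem \ref{thm:peak} describes the solution around a peak. We do not treat non-integrable $\gamma$, and we have no closed formula for $L_p$.

Theorem \ref{thm:shape} follows from Kahane's interpolation \cite{Kah} and superadditivity. For the other results we use the transfer operator method \cite{HH}, in the form developed for products of random matrices in \cite{GLP,BM}. We make the noise white in time by letting the Brownian path carry a memory; a related Markov chain of path segments appears in \cite{GRZ}. For deterministic path interactions, precise limit theorems are usually obtained from renewal structures \cite{Iof,MV}, which we do not have for non-integer $p$. The main new estimate is Proposition \ref{prop:forget}: on the rare environments that carry the $p$th moment, the polymer forgets its initial condition exponentially fast. Intermittency forces two polymers to meet often, and each meeting is a chance to exchange them.

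Section 2 describes the noise, two representations of the solution and the transfer operators. Section 3 contains the theorems and their proofs, followed by the auxiliary results that they use.

\section{Preliminaries}

We write $p_t$ for the heat kernel, $\Lambda_\varepsilon=\Lambda*p_\varepsilon$, and $\|\cdot\|_a$ for the $L^a$ norm with respect to all the randomness present. The constants $C,c>0$ may change from line to line. As in \cite{HHN}, $\gamma$ and $\Lambda$ are nonnegative and nonnegative definite, $\Lambda$ may be the Dirac mass if $d=1$, and $\mu$ is the Fourier transform of $\Lambda$. The following is assumed throughout.

\begin{hypothesis}\label{H1}
$\gamma\in L^1(\R)$ and $\int_{\R^d}(1+|k|^2)^{-1}\mu(dk)<\infty$.
\end{hypothesis}

By \cite{HHNT}, equation \eqref{SHE} has a unique mild Skorohod solution, given by its chaos expansion. Extend the noise to $t\in\R$ and convolve it with Gaussian kernels, so that its covariance becomes $\gamma_\varepsilon\Lambda_\varepsilon$. The corresponding solution is
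\begin{equation}\label{FK}
u^\varepsilon(t,x)=\bE_x\big[u_0(X_t)e^{H(X)-Q(X,X)/2}\big],\quad
Q(X,Y)=\lambda^2\!\int_0^t\!\!\int_0^t\gamma_\varepsilon(s-r)\Lambda_\varepsilon(X_s-Y_r)\,dr\,ds,
\end{equation}
where $X$ is a Brownian motion and $H$ is a centered Gaussian field with covariance $Q$. Let $Q_\tau$ be the part of $Q$ with $s\le\tau$. Hypothesis \ref{H1} gives $\int_0^\delta\|\Lambda_s\|_\infty ds\to0$ as $\delta\to0$. Hence Khasminskii's lemma, applied for fixed $Y$, yields
\begin{equation}\label{Khas}
\bE_x e^{aQ_\tau(X,Y)}\le e^{C_a(1+\tau)},\qquad a>0,
\end{equation}
uniformly in $x,Y,t,\varepsilon$. Computing integer moments from \eqref{FK} and using H\"older's inequality, we get
\begin{equation}\label{gauss}
\|u^\varepsilon(t,x)\|_a\le\exp\big(C_at-c|x|^2/t\big),\qquad t\ge1,\ a\ge1 .
\end{equation}
On each chaos the convolution is a contraction that tends strongly to the identity. Thus $u^\varepsilon(t,x)\to u(t,x)$ in $L^2$, and then in every $L^a$.

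Let $Q'$ be another bounded covariance. Let $Z_\kappa$ be the expression in \eqref{FK}, or its average over $x$ in a cube, with $Q$ replaced by $Q'+\kappa(Q-Q')$. Gaussian integration by parts gives Kahane's formula
\begin{equation}\label{Kah}
\frac{d}{d\kappa}\EE Z_\kappa^p=\frac{p(p-1)}2\,\EE\big[Z_\kappa^p\,\langle Q-Q'\rangle_\kappa\big],
\end{equation}
where $\langle\cdot\rangle_\kappa$ averages over two independent paths drawn from the Gibbs measure with normalization $Z_\kappa$.

The rest of this section prepares the exact asymptotics, for which we need more.

\begin{hypothesis}\label{H2}
\begin{itemize}
\item[(i)] $\gamma(t)=\int_0^\infty\phi(s)\phi(s+|t|)ds$, where $0\le\phi(s)\le Ce^{-cs}$ and $\int_0^\infty\phi>0$.
\item[(ii)] $\int_{|y-x|\le1}\Lambda(y)dy\to0$ as $|x|\to\infty$.
\item[(iii)] $\limsup_{R\to\infty}R^{2-d}\int_{|y|\le R}\Lambda(y)dy=\infty$.
\end{itemize}
\end{hypothesis}

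Condition (i) covers $e^{-|t|}$ and white noise mollified in time by a bump function. Conditions (ii) and (iii) hold for the Dirac mass in $d=1$, for $|x|^{-\beta}$ with $0<\beta<2\wedge d$, and for $\prod_i|x_i|^{-\beta_i}$ with $0<\beta_i<1$ and $\sum_i\beta_i<2$. By Brownian scaling we may lengthen the unit of time. We therefore assume $\phi(s)\le Ce^{-2s}$ and $\int_0^1\phi>0$, and we set $\phi=0$ on $(-\infty,0)$.

Let $\mathcal H_0$ be the Hilbert space with inner product $\lambda^2\iint f(x)f'(y)\Lambda(x-y)dxdy$. Inner products of nonnegative measures in $\mathcal H_0$ are nonnegative. Let $\xi$ be an isonormal process on $L^2(\R_+;\mathcal H_0)$, and put $\cE(f)=e^{\xi(f)-\|f\|^2/2}$. We use jointly measurable versions.

Fix $p>1$ and $\vartheta\in\R^d$. From now on, except in the proof of Theorem \ref{thm:shape}, Brownian motions have drift $\vartheta$. For a path $X$ on $[0,t]$ define
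\[
m^X(s)=\int_0^t\phi(s-r)\delta_{X_r}\,dr,\qquad s\ge0 .
\]
Then $\langle m^X,m^Y\rangle$ is the unmollified $Q(X,Y)$. Let $m^k$ be the contribution of $r\in[k,k+1]$ to $m^X$, and let $e_k=\|\int_k^{k+1}\delta_{X_r}dr\|_{\mathcal H_0}^2$ be the energy of this block. We have
\begin{equation}\label{energy}
\|m^k(s)\|_{\mathcal H_0}\le Ce^{-2(s-k)}\sqrt{e_k}\,\one_{\{s\ge k\}},\qquad
\bE[e^{ae_k}\mid X_k,X_{k+1}]\le C_a\quad(a>0).
\end{equation}
To see the second bound, write the moments of $e_k$ in Fourier variables: they are largest for the bridge from $0$ to $0$. Each half of that bridge has a bounded density with respect to Brownian motion. For Brownian motion, apply Jensen's inequality in one time variable and Khasminskii's lemma in the other.

Let $g(y)=e^{\vartheta\cdot y}u_0(y)$. Let $\varepsilon\to0$ in \eqref{FK}, reflect the path and apply Girsanov's theorem. For fixed $(t,x)$ this gives, in law as processes in $y$,
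\begin{equation}\label{rep}
u(t,x+y)=e^{-\vartheta\cdot(x+y)+|\vartheta|^2t/2}\,U^y,\qquad U^y=\bE_{-y}\big[g(x-X_t)\cE(m^X)\big].
\end{equation}
We write $U(t,x)$ or $U$ for $U^0$.

Next we describe the memory of a path. Put $|m|^2=\int_0^\infty e^{2s}\|m(s)\|_{\mathcal H_0}^2ds$ and $w(m)=e^{8p|m|^2}$. Let $\mathcal M$ be the closure in this norm of the set of $m$ such that $m(s)$ is a nonnegative measure of mass at most $\int_s^\infty\phi$. For $m\in\mathcal M$ and a path $X$ on $[0,n]$, set $M=m+m^X$. The memory at time $n$ is $m_n=M(n+\cdot)\in\mathcal M$, and the weight of the path is
\[
\Gamma_n(m,X)=\cE(M\one_{[0,n]})\frac{w(m_n)}{w(m)}=\frac1{w(m)}\exp\big(\xi(M\one_{[0,n]})+\mathcal A_n(M,M)\big).
\]
Here $\mathcal A_n$ is the symmetric bilinear form with $\mathcal A_n(M,M)=8p|M(n+\cdot)|^2-\frac12\|M\one_{[0,n]}\|^2$. Treat $m$ as a block $m^{-1}$ with energy $e_{-1}=|m|^2$. By \eqref{energy}, for $n\ge1$,
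\begin{equation}\label{pair}
|\mathcal A_n(m^k,m^l)|\le Ce^{-|k-l|}\sqrt{e_ke_l},\qquad
|m_n|^2\le\tfrac12|m|^2+C\sum_{k=0}^{n-1}e^{k-n}e_k .
\end{equation}
The first bound also holds for $\langle m^k,m^l\rangle$, for blocks of different paths, and for signed $m$. Since $\|\cE(f)\|_a=e^{(a-1)\|f\|^2/2}$, we obtain
\begin{equation}\label{crude}
\|\Gamma_n(m,X)\|_{4p}\le e^{Cn-|m|^2},\qquad\|\Gamma_1(m,X)-\Gamma_1(m',X)\|_{3p}\le C|m-m'| .
\end{equation}
The second inequality follows from the first by differentiating along the segment from $m$ to $m'$.

Let $\eta$ be a probability measure on $\R^d\times\mathcal M$, used as the law of $(X_0,m)$. Put $Z_n(\eta)=\bE_\eta\Gamma_n$. The \emph{polymer measure} $\nu_n^\eta$ has density $\Gamma_n/Z_n(\eta)$, and $\eta_n$ is the law of $(X_n,m_n)$ under it. We denote by $\dd(\eta,\eta')$ the Wasserstein distance for the cost that equals $1$ if $x\ne x'$ and $1\wedge|m-m'|$ if $x=x'$.

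We observe the polymer from an extra Brownian motion $B$, started at $0$, which accounts for one factor of $U^p$. Expectation over $B$ is included in $\EE$. A \emph{state} is a pair $\sigma=(\zeta,\eta)$, where $\zeta\in\mathcal M$ is the memory of $B$, and $\dd(\sigma,\sigma')=1\wedge|\zeta-\zeta'|+\dd(\eta,\eta')$. The state $\sigma_n$ is $(\zeta_n,\eta_n)$ translated by $-B_n$. Define
\[
G_n(\sigma)=\Gamma_n(\zeta,B)Z_n(\eta)^{p-1},\qquad\Sigma_n=(B_n,\log Z_n(\eta)),\qquad
T_z\Phi(\sigma)=\EE\big[G_1(\sigma)e^{z\cdot\Sigma_1}\Phi(\sigma_1)\big]
\]
for $z=(z_1,z_2)\in\mathbb C^d\times\mathbb C$ with small real part. Because $\xi$ is white in time and homogeneous in space, $T_z^n\Phi(\sigma)=\EE[G_n(\sigma)e^{z\cdot\Sigma_n}\Phi(\sigma_n)]$. All initial states are driven by the same $(B,\xi)$. The reference state is $\so=(0,\eta^\circ)$ with $\eta^\circ=\delta_{(0,0)}$, and $Z_n^\circ=Z_n(\eta^\circ)$.

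Let $\alpha=\frac12\min(p-1,1)$. For $a,b\ge0$ and bounded $z_2$ with $|\mathrm{Re}\,z_2|\le\alpha$,
\begin{equation}\label{elem}
|a^{p-1+z_2}-b^{p-1+z_2}|\le C|a-b|^\alpha(1+a+b)^p .
\end{equation}
Together with \eqref{crude} and Minkowski's inequality, this shows that
\begin{equation}\label{holder}
\EE\big|(G_1e^{z\cdot\Sigma_1})(\sigma)-(G_1e^{z\cdot\Sigma_1})(\sigma')\big|\le C\,\dd(\sigma,\sigma')^\alpha
\end{equation}
for bounded $z$ with $|\mathrm{Re}\,z|\le\alpha$.

We shall use two results from functional analysis. A locally bounded function with values in a Banach space is analytic if it is analytic against a separating family of functionals \cite{AN}. If, for infinitely many $n$, the image of the unit ball under $T^n$ is covered by finitely many sets of diameter $Cr^n$, then the spectrum of $T$ outside the closed disc of radius $r$ consists of isolated eigenvalues of finite algebraic multiplicity \cite{Nus}.

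\section{Main results}

We begin with the sharpness of the front, which needs only Hypothesis \ref{H1}.

\begin{theorem}\label{thm:shape}
For every real $p>1$ the limit
\[
L_p(v)=\lim_{t\to\infty}\frac1t\log\EE u^p(t,vt)
\]
exists, locally uniformly in $v$. It is even, concave and independent of $u_0$, and $-p|v|^2/2\le L_p(v)\le C-c|v|^2$. If $L_p(0)>0$, then $c_p=\max\{|v|:L_p(v)\ge0\}$ is positive and finite, and
\[
\mathscr S(\varrho)>0\ \text{ for }\varrho<c_p,\qquad\mathscr S(\varrho)<0\ \text{ for }\varrho>c_p .
\]
\end{theorem}

\begin{proof}
Let $V(t,x)=\int_{[0,1]^d}u(t,x+z)dz$ and $\ell(t,x)=\log\EE V^p(t,x)$. By Jensen's inequality and \eqref{gauss}, $\ell/t$ is bounded when $t\ge1$ and $x/t$ is bounded. We claim that for $a\ge1$,
\begin{equation}\label{super}
\ell(t+a+s,x+y+z)\ge\ell(t,x)+\ell(s,y)-C(a+|z|^2/a).
\end{equation}
It suffices to prove this for $u^\varepsilon$. In the covariance $Q$, keep only the squares $[0,t]^2$ and $[t+a,t+a+s]^2$. By \eqref{Kah} this lowers the moment. Then insert the factor $u_0(X_t-y-z)/\|u_0\|_\infty$ and require $X_{t+a}\in y+[0,1]^d$. The transition density over $[t,t+a]$ is now at least $e^{-C(a+|z|^2/a)}$. What remains is a product of independent copies of $V(t,x)$ and $V(s,y)$, which proves \eqref{super}. The same argument allows $\ell(t,x)$ to be computed from any other admissible initial condition.

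Define $L_p(v)$ as the upper limit of $\ell(t,x)/t$ as $t\to\infty$ and $x/t\to v$. Given $\epsilon>0$, choose $s>1/\epsilon$ and $y$ with $|y/(s+1)-v|<\epsilon$ and $\ell(s,y)\ge(s+1)(L_p(v)-\epsilon)$. Let $t$ be large and $|x/t-v|<\epsilon$. Use \eqref{super} to join $\lfloor(1-\epsilon)t/(s+1)\rfloor$ copies of $(s,y)$. Take $a=1$ and $z=0$ in all the gaps except one, where $a\in[\epsilon t,2\epsilon t]$ and $|z|\le C\epsilon t$. This gives $\ell(t,x)\ge t(L_p(v)-C\epsilon)$. So the limit exists along every sequence with $x/t\to v$, and the convergence is locally uniform. Concavity and independence of $u_0$ follow from \eqref{super}, and evenness follows by reflection.

To pass to point values, let $Q'$ be the part of $Q$ over $[1,t]^2$. In \eqref{Kah}, $Z_1=u^\varepsilon(t,x)$, and $Z_0$ has the law of $p_1*u^\varepsilon(t-1,\cdot)(x)$. By \eqref{Khas}, all exponential moments of $D=Q-Q'\ge0$ are bounded uniformly in $t$ and $\varepsilon$. Two applications of the Cauchy--Schwarz inequality give, for every $K$,
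\[
\EE\big[Z_\kappa^p\langle D\one_{\{D>\epsilon t\}}\rangle_\kappa\big]\le C\big(\EE Z_\kappa^{2p-2}\big)^{1/2}\big(\bE_x^{\otimes2}[D^2\one_{\{D>\epsilon t\}}e^Q]\big)^{1/2}\le C_{K,\epsilon}e^{-Kt}.
\]
Hence $\EE Z_0^p\le\EE Z_1^p\le e^{C\epsilon t}(\EE Z_0^p+C_{K,\epsilon}e^{-Kt})$, and we may remove the mollification. Moreover,
\[
cV(t-1,x)\le p_1*u(t-1,\cdot)(x)\le C\sum_{j\in\mathbb Z^d}e^{-|j|^2/4}V(t-1,x+j).
\]
By Minkowski's inequality, $u$ and $V$ have the same limit. The bounds on $L_p$ come from Jensen's inequality and \eqref{gauss}. Finally, \eqref{gauss} gives $\mathscr S(\varrho)=\max_{|v|\ge\varrho}L_p(v)$, and concavity gives the last assertion.
\end{proof}

\begin{remark}
Suppose $L_p(0)>0$. From $2L_p(v)\ge L_p(0)+L_p(2v)$ we get $c_p\ge\frac12\sqrt{2L_p(0)/p}$. Also, $L_p(v)$ is convex in $p$ and equals $-|v|^2/2$ at $p=1$, so $c_{p'}>c_p$ whenever $p'>p$.
\end{remark}

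We now turn to the exact asymptotics.

\begin{theorem}\label{thm:exact}
Assume Hypothesis \ref{H2}. Then $L_p(v)$ is real analytic on $(1,\infty)\times\R^d$, with $L_p(0)>0$, $\partial_p^2L_p>0$ and $\nabla^2L_p$ negative definite. Fix $p>1$ and $v\in\R^d$, and set $\theta=-\nabla L_p(v)$ and $a=\partial_pL_p(v)$. There is a constant $A=A(p,v,u_0)\in(0,\infty)$ such that, as $t\to\infty$ with $|y|+|b|=o(\sqrt t)$,
\begin{align}
\EE u^p(t,vt+y)&\sim A\,t^{-d/2}\,e^{tL_p(v)-\theta\cdot y},\label{moment}\\
\PP\big(u(t,vt+y)>e^{at+b}\big)&\sim\frac{A\,t^{-(d+1)/2}}{p\sqrt{2\pi\,\partial_p^2L_p(v)}}\,e^{-t(pa-L_p(v))-\theta\cdot y-pb}.\label{tail}
\end{align}
Moreover, $\EE u^p(t,vt+y)\le Ct^{-d/2}e^{tL_p(v)-\theta\cdot y}$ for all $t\ge1$ and $y\in\R^d$.
\end{theorem}

\begin{proof}
Let $L^*(p,\theta)=\sup_v(L_p(v)+\theta\cdot v)$. We start from arbitrary $p>1$ and $\theta\in\R^d$, and set
\begin{equation}\label{rho}
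\vartheta=\theta/p,\qquad\rho=\exp\big(L^*(p,\theta)-p|\vartheta|^2/2\big).
\end{equation}
We use the space $\cB$, the function $h$ and the functional $\varpi$ of Proposition \ref{prop:gap} below.

\step{Step 1: Reduction to the transfer operators.}
Write $t=n+\tau$ with $0\le\tau<1$. With $X$ a path on $[0,\tau]$, let
\[
F_y(x,m)=\frac{\bE_x[g(y-X_\tau)\cE(m+m^X)]}{w(m)},\qquad
\Psi_{y,l}(\sigma)=\EE\big[F_y(0,\zeta)\,\eta(F_y)^{p-1}f(\log\eta(F_y)-l)\big].
\]
Take $y=x-B_n$, and compute $F_y$ from the noise after time $n$ seen from $B_n$. If $\so_n=(\zeta,\eta)$, then $U=Z_n^\circ\,\eta(F_y)$. Also, $U$ is the expectation over $B$ of $\Gamma_n(0,B)F_y(0,\zeta)$. Therefore
\begin{equation}\label{link}
\EE\big[U^pf(\log U-l)\big]=\EE\big[G_n(\so)\,\Psi_{(x,l)-\Sigma_n}(\so_n)\big].
\end{equation}
As in \eqref{crude}, $F_y(x,m)$ is bounded and Lipschitz in $m$ in $L^{3p}$, with constants $Ce^{-|y-x|}$. Suppose that $f$ is Lipschitz and $0\le f(l)\le Ce^{-\alpha|l|}$. The function $a^{p-1}f(\log a-l)$ satisfies the bound \eqref{elem}. So the $\Psi_{y,l}$ are uniformly $\alpha$-H\"older, and hence bounded in $\cB$. In the supremum norm they are uniformly continuous in $(y,l)$ and at most $Ce^{-|y|-\alpha|l|}$. For $f=1$ the same holds with the variable $l$ omitted. These bounds are uniform in $\tau$.

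\step{Step 2: Analyticity and curvature.}
For small $z$, the operator $T_z$ has a simple dominant eigenvalue $\rho(z)$. This eigenvalue and its spectral projection are analytic in $z$. So is the $\cB$-valued function $\Psi^z=\int e^{z_1\cdot y}\EE[F_y(0,\zeta)\eta(F_y)^{p-1+z_2}]dy$. As in \eqref{link},
\[
\int e^{z_1\cdot x}\,\EE U(t,x)^{p+z_2}dx=T_z^n\Psi^z(\so).
\]
For real $z$, the exponential rate of the left side is given by \eqref{rep}, \eqref{gauss} and Theorem \ref{thm:shape}. At $z=0$ it is $\log\rho$, which forces $\varpi(\Psi^0)>0$ for each $\tau$. The coefficient of $\rho(z)^n$ on the right side is then nonzero for small $z$, and
\begin{equation}\label{ident}
\log\rho(z)=L^*\big(p+z_2,\,z_1+(p+z_2)\vartheta\big)-(p+z_2)|\vartheta|^2/2 .
\end{equation}
Thus $L^*$ is analytic.

Let $k\in\R^{d+1}\setminus\{0\}$. By Proposition \ref{prop:gap}(c), $s\mapsto\log\rho(isk)$ is not affine. Let $\varkappa s^j$, $j\ge2$, be its first nonlinear term. Under the probability proportional to $G_n(\so)$, the characteristic function of $n^{-1/j}k\cdot(\Sigma_n-n\nabla\log\rho(0))$ converges to $e^{\varkappa s^j}$. A characteristic function of the form $1+o(s^2)$ is constant, so $j=2$ and $\varkappa<0$. Hence the Hessians of $\log\rho$ and of $L^*$ are positive definite.

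Since $L^*\ge|\theta|^2/2p$, the map $\theta\mapsto v=\nabla_\theta L^*$ is a diffeomorphism of $\R^d$. Legendre duality now gives the stated regularity of $L$, together with
\[
\theta=-\nabla L_p(v),\qquad a=\partial_pL^*,\qquad\partial_p^2L_p(v)=\det\nabla^2_{p,\theta}L^*\big/\det\nabla_\theta^2L^* .
\]
Lemma \ref{lem:growth} with $\vartheta=0$ gives $L_p(0)=L^*(p,0)>0$.

\step{Step 3: A local limit theorem.}
Let $D=d+1$, and let $\mathsf V$ be the Hessian of $\log\rho$ at $0$. For $0\le\Phi\in\cB$, the measure $\rho^{-n}\EE[G_n(\sigma)\Phi(\sigma_n);\Sigma_n\in\cdot\,]$ has Fourier transform $\rho^{-n}T_{ik}^n\Phi(\sigma)$. Near $k=0$ this equals
\[
(\rho(ik)/\rho)^n\big(h(\sigma)\varpi(\Phi)+O(|k|)\big)+O(e^{-cn}).
\]
On compact sets that avoid $0$ it is exponentially small. These estimates are uniform in $\sigma$ and for $\Phi$ bounded in $\cB$. Fourier inversion against test functions with compactly supported transform gives the local limit theorem for cubes, as in \cite[Section 10.4]{Bre}. Approximating the family $\Psi$ of Step 1 by step functions of $(y,l)$, we obtain
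\begin{align}
\rho^{-n}\EE[G_n(\sigma)\Psi_{\mathsf x-\Sigma_n}(\sigma_n)]&\le C(1+n)^{-D/2},\label{LLT1}\\
\rho^{-n}\EE[G_n(\sigma)\Psi_{\mathsf x-\Sigma_n}(\sigma_n)]&=\frac{h(\sigma)\,\varpi(\Psi^0)\int f+o(1)}{(2\pi n)^{D/2}\sqrt{\det\mathsf V}} .\label{LLT2}
\end{align}
The first holds for all $\sigma$ and $\mathsf x$, and the second for $\mathsf x=n\nabla\log\rho(0)+o(\sqrt n)$. By approximation from above and below, both extend to $f(l)=e^{-pl}\one_{\{l>0\}}$. For $f=1$ the same argument applies with $B_n$ in place of $\Sigma_n$. Then $D=d$, $\mathsf V=\nabla_\theta^2L^*$, and the factor $\int f$ is absent.

By \eqref{ident}, $\nabla\log\rho(0)=(v,\,a+\vartheta\cdot v-|\vartheta|^2/2)$. Take $x=vt+y$ and $l=at+b+\vartheta\cdot x-|\vartheta|^2t/2$ in \eqref{link}. With the two choices of $f$ above, \eqref{rep} gives the uniform bound, \eqref{moment} and \eqref{tail}, except that $A$ is so far a positive function $A(t)$ of period $1$.

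The proof works equally with any unit of time $t_0\ge1$. Comparing the two forms of \eqref{moment}, we find $A(t+t_0)-A(t)\to0$. This difference has period $1$, so it vanishes, and $A$ is constant.
\end{proof}

The set $\{L_p\ge0\}$ is therefore a strictly convex body with analytic boundary. Near that boundary the moments form a traveling wave.

\begin{corollary}\label{cor:wave}
Assume Hypothesis \ref{H2}, and let $p>1$ and $|\mathbf e|=1$. Let $c_{\mathbf e}>0$ solve $L_p(c_{\mathbf e}\mathbf e)=0$, and let $\theta$ and $A$ correspond to $v=c_{\mathbf e}\mathbf e$. Then $\theta\cdot\mathbf e>0$ and, locally uniformly in $y$,
\[
\lim_{t\to\infty}\EE u^p\Big(t,\Big(c_{\mathbf e}t-\frac{d\log t}{2\,\theta\cdot\mathbf e}\Big)\mathbf e+y\Big)=Ae^{-\theta\cdot y}.
\]
Furthermore,
\[
\sup\{s:\EE u^p(t,s\mathbf e)\ge1\}=c_{\mathbf e}t-\frac{d\log t}{2\,\theta\cdot\mathbf e}+\frac{\log A}{\theta\cdot\mathbf e}+o(1).
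\]
\end{corollary}

\begin{proof}
Concavity gives $\theta\cdot v\ge L_p(0)>0$. The first limit is a case of \eqref{moment}. The uniform bound in Theorem \ref{thm:exact} shows that the moment is less than $1$ at all points farther out on the ray, beyond a bounded distance.
\end{proof}

The next theorem concerns the solution itself.

\begin{theorem}\label{thm:peak}
In the setting of Theorem \ref{thm:exact}, condition on $u(t,vt)>e^{at}$. Then the finite-dimensional distributions of $\{u(t,vt+y)/u(t,vt),\ y\in\R^d\}$ converge to those of a strictly positive random field. The limit does not depend on $u_0$.
\end{theorem}

\begin{proof}
Take $x=vt$, $f(l)=e^{-pl}\one_{\{l>0\}}$, and $l$ as above with $b=0$. Let $\mathbb Q_t$ be the law of $(B,\xi)$ whose density is proportional to the integrand on the right of \eqref{link}, before the expectation that defines $\Psi$ is taken. Its marginal in $\xi$ is the conditional law. Its normalization is of order $\rho^nn^{-D/2}$, with $D=d+1$.

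Fix $y$ and let $\eta'=\delta_{(-y,0)}$. Put $R_j=Z_j(\eta')/Z_j^\circ$ for $j\le n$, and $R_{n+1}=U^y/U$. Bound $1\wedge|R_{j+1}/R_j-1|$ by $|R_{j+1}/R_j-1|^\alpha$. Use \eqref{LLT1} for the time after $j+1$, and \eqref{crude} for the step from $j$ to $j+1$ (or the bounds on $F$ if $j=n$). With Proposition \ref{prop:forget}(b), this gives
\[
\mathbb Q_t\big[1\wedge|R_{j+1}/R_j-1|\big]\le C(j+1)^{D/2}\rho^{-j}\,\EE\big[(Z_j^\circ)^p\,\dd(\eta_j^\circ,\eta_j')^\alpha\big]\le Ce^{-cj}.
\]
So $U^y/(UR_N)\to1$ in $\mathbb Q_t$-probability as $N\to\infty$, uniformly in large $t$.

For fixed $N$, \eqref{LLT1} and \eqref{LLT2} show that the density of $\mathbb Q_t$ restricted to $[0,N]$ converges in $L^1$ to $\rho^{-N}G_N(\so)h(\so_N)/h(\so)$. These densities are consistent and do not involve $u_0$. They define a joint law of the sequences $(R_j)$ for finitely many $y$. By the last display, each sequence has a limit in $(0,\infty)$ under this law. The theorem follows from \eqref{rep}.
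\end{proof}

It remains to prove the results used above. From here on we assume Hypothesis \ref{H2}, and $\rho$ is given by \eqref{rho}.

\begin{proposition}\label{prop:gap}
There is a Banach space $\cB$ of bounded measurable functions of the state, whose norm dominates the supremum norm and is dominated by the $\alpha$-H\"older norm, with the following properties.
\begin{itemize}
\item[(a)] The map $z\mapsto T_z$ is analytic in a strip $|\mathrm{Re}\,z|<\delta_0$.
\item[(b)] $\|\rho^{-n}T_0^n\Phi-\varpi(\Phi)h\|_\cB\le Ce^{-cn}\|\Phi\|_\cB$. Here $0\le h\in\cB$, $h(\so)>0$, and $\varpi$ is a positive linear functional on bounded measurable functions with $\varpi(1)=1$.
\item[(c)] For $k\in\R^{d+1}\setminus\{0\}$, the spectral radius of $T_{ik}$ is less than $\rho$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: The space.}
Let $G_n^+=G_n\prod_{j<n}e^{\delta_0|\Sigma_{j+1}-\Sigma_j|}$. For $\delta_0=\alpha$, iterating \eqref{crude} gives $\EE G_n^+\le C^n$. By H\"older's inequality and Proposition \ref{prop:forget}(c), we can fix a smaller $\delta_0$ and $r\in(1,\rho)$ such that
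\begin{equation}\label{contr}
\sup_\sigma\EE\big[G_n^+(\sigma)\,\dd(\sigma_n,\so_n)^\alpha\big]\le Cr^n .
\end{equation}
Define $\cB$ by the norm $\|\Phi\|_\infty+[\Phi]$, where
\[
[\Phi]=\sup_{n\ge0}\sup_\sigma r^{-n}\,\EE\big[G_n^+(\sigma)|\Phi(\sigma_n)-\Phi(\so_n)|\big].
\]
This space is complete, and it contains the bounded $\alpha$-H\"older functions by \eqref{contr}. The Markov property, \eqref{holder} and \eqref{contr} give
\[
[T_z\Phi]\le r[\Phi]+C\|\Phi\|_\infty,
\]
locally uniformly in the strip. Since $T_z\Phi(\sigma)$ is analytic for each $\Phi$ and $\sigma$, part (a) follows.

\step{Step 2: The essential spectrum.}
Let $T=T_{ik}$ with $k$ real, and let $\rho_1>\rho$. Lemma \ref{lem:growth} gives $\sup_\sigma\EE G_n(\sigma)\le C\rho_1^n$. Iterating the last display,
\begin{equation}\label{LY}
\|T^n\Phi\|_\cB\le r^n\|\Phi\|_\cB+C\rho_1^n\|\Phi\|_\infty .
\end{equation}
Put $K_n\Phi(\sigma)=\EE[G_n(\sigma)e^{ik\cdot\Sigma_n}\Phi(\so_n)]$. Then $\|T^n\Phi-K_n\Phi\|_\infty\le r^n[\Phi]$, and so $\|T^{2n}\Phi-K_n^2\Phi\|_\infty\le C(r\rho_1)^n\|\Phi\|_\cB$.

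By \eqref{crude}, $\sup_\sigma\|G_n(\sigma)\|_2\le e^{Cn}$. Hence $K_n^2$ factors through the operator on $L^2(\PP)$ with kernel $(G_ne^{ik\cdot\Sigma_n})(\so_n(\omega),\omega')$, which is Hilbert--Schmidt. Thus $K_n^2$ is compact for the supremum norm. By \eqref{LY}, the image of the unit ball of $\cB$ under $T^{3n}$ is covered by finitely many sets of diameter $C(r\rho_1^2)^n$. So $T$ has spectral radius at most $\rho$ and essential spectral radius at most $(r\rho^2)^{1/3}<\rho$.

\step{Step 3: The eigenvalue $\rho$.}
By Lemma \ref{lem:growth}, $T_0^n1(\so)=\rho^{n+o(n)}$. Pringsheim's theorem shows that $\rho$ lies in the spectrum of $T_0$, so it is a pole of some order $j$. The operator $\Pi=\lim_{s\downarrow\rho}(s-\rho)^j(s-T_0)^{-1}$ is positive and nonzero. Hence $h=\Pi1\ge0$ is nonzero, and $T_0h=\rho h$. If $h(\so)=0$, then $h(\so_n)=0$ a.s., and $\rho^nh\le r^n[h]$ for all $n$. Therefore $h(\so)>0$.

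Let $\varpi$ be a weak$^*$ cluster point, as $s\downarrow\rho$, of the functionals
\[
\Phi\mapsto\frac{(s-\rho)^j}{h(\so)}\sum_{n\ge0}s^{-n-1}T_0^n\Phi(\so)
\]
on bounded measurable functions. It is positive, $\varpi(1)=1$ and $\varpi T_0=\rho\varpi$. Set
\[
\cS_{K,\epsilon}=\{\sigma:\ |\zeta|\le K,\ \eta(|x|+|m|>K)\le\epsilon\},\qquad0<\epsilon<1 .
\]
If $\sigma_n\notin\cS_{K,\epsilon}$, then $\dd(\sigma_n,\so_n)\ge\epsilon/2$ or $\so_n\notin\cS_{K-1,\epsilon/2}$. By invariance,
\[
\varpi(\cS_{K,\epsilon}^c)\le C_\epsilon(r/\rho)^n+e^{Cn}\,\PP(\so_n\notin\cS_{K-1,\epsilon/2})^{1/2}.
\]
Thus $\varpi(\cS_{K,\epsilon})\to1$ as $K\to\infty$. Fix $\cS=\cS_{K,1/2}$ with $\varpi(\cS)>0$, and $\epsilon_0>0$ with $e^{\epsilon_0}r<\rho$. For $\sigma\in\cS$, Lemma \ref{lem:start}(b) applied to a multiple of $h(\so_n)$ gives
\[
\rho^nh(\so)\le e^{\epsilon_0n}\big(\rho^nh(\sigma)+Cr^n\big)+C .
\]
Taking $n$ large, we get $\inf_\cS h>0$. So $\Pi h(\so)=\varpi(h)h(\so)>0$. If $j\ge2$ then $\Pi$ would annihilate the eigenfunction $h$. Hence $j=1$.

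\step{Step 4: Peripheral eigenvalues when $k_2=0$.}
Let $k=(k_1,k_2)$ be real, and suppose $T_{ik}\Phi=\beta\rho\Phi$ with $|\beta|=\|\Phi\|_\infty=1$. Put $\Delta_n=T_0^n|\Phi|-\rho^n|\Phi|$. Then $\rho^{-n}\Delta_n$ is nonnegative and increasing in $n$, and $\varpi(\Delta_n)=0$.

Assume $k_2=0$. For each $n$ choose $\sigma\in\cS$ with $\Delta_n(\sigma)\le1$. Choose $\upsilon$ with $|\upsilon|=1$ and $\upsilon T_{ik}^n\Phi(\sigma)\ge0$. The variable
\[
Y=|\Phi(\so_n)|-\mathrm{Re}\big(\upsilon e^{ik_1\cdot B_n}\Phi(\so_n)\big)\in[0,2]
\]
satisfies $\EE[G_n(\sigma)Y]\le Cr^n$. By Lemma \ref{lem:start}(b), $\Delta_n(\so)\le\EE[G_n(\so)Y]=o(\rho^n)$. By monotonicity, $\Delta_n(\so)=0$ for all $n$.

Normalize so that $\Phi(\so)\ge0$. Equality in the triangle inequality gives $e^{ik_1\cdot B_n}\Phi(\so_n)=\beta^n|\Phi(\so_n)|$ a.s. Consequently, for every state $\sigma$,
\[
\Phi(\sigma)=\lim_{n\to\infty}\rho^{-n}\EE\big[G_n(\sigma)|\Phi(\so_n)|\big]\ge0 .
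\]
If $\Phi(\so)=0$, then $\Phi(\so_n)=0$ a.s.\ and $\Phi=0$. So $\Phi(\so)>0$, and the eigenspace has dimension one. Also $e^{ik_1\cdot B_1}=\beta$ with positive probability, which forces $k_1=0$ and $\beta=1$. This proves (b), and (c) for $k_2=0$.

\step{Step 5: The case $k_2\ne0$.}
By (b), $|\Phi|\le\varpi(|\Phi|)h$, so $c_0=\varpi(|\Phi|)/2>0$. Part (b) at the states $(m,\delta_{(0,m)})$ and Minkowski's inequality give $\sup_\eta\EE Z_n(\eta)^p\le C\rho^n$. Take $\epsilon$ small and then $K$ large. For each $n$ there is $\sigma\in\cS_{K,\epsilon}$ with $|\Phi(\sigma)|\ge c_0$ and $\Delta_n(\sigma)\le1$. We write $G_n=G_n(\sigma)$.

Let $\hat Z$ be the contribution to $Z_n(\eta)$ of the paths with $\sup_{[0,1]}|X|>2K$. Conditioning at time $1$ shows that $\rho^{-n}\EE\hat Z^p$ is as small as we like, uniformly in $n$. By H\"older's inequality we may therefore assume
\begin{equation}\label{tight}
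\EE[G_n;\ \hat Z\ge Z_n(\eta)/2]\le c_0\rho^n/2 .
\end{equation}
Let $\sigma'$ be the state at time $n$ of the chain restarted from $\so$ at time $1$. With $\upsilon$ as in Step 4, put $\chi=\upsilon e^{ik\cdot\Sigma_n}\Phi(\sigma')$ and $Y=\big|\chi-|\chi|\big|$. Since $\EE[G_n|\Phi(\sigma_n)-\Phi(\sigma')|]\le Cr^n$,
\[
\EE[G_nY^2]\le Cr^n,\qquad\EE[G_n|\chi|]\ge c_0\rho^n-Cr^n .
\]

Now shift $\xi$ by $f_0=c\one_{[0,1]}\otimes p_1$, and mark shifted variables with a tilde. The masses of $M(s)$ are bounded, and $\Lambda_1$ is bounded and strictly positive. So for small $c$ we have $0\le\langle f_0,M\rangle\le1/|k_2|$ for all $M$, and $\langle f_0,M\rangle\ge c_K>0$ if $\sup_{[0,1]}|X|\le2K$. In particular $\tilde G_n\ge G_n$. By the Cameron--Martin formula,
\[
\EE[G_n\tilde Y]\le\EE[G_nY\cE(f_0)]\le\EE[G_nY^2]^{1/2}\,\EE[G_n\cE(f_0)^2]^{1/2}=o(\rho^n).
\]
The shift leaves $\sigma'$ unchanged, so $|\tilde\chi|=|\chi|$ and $\EE[G_n|\tilde\chi-\chi|]=o(\rho^n)$. But outside the event in \eqref{tight}, the shift rotates $\chi$ by an angle between $|k_2|c_K/2$ and $1$. Hence $\EE[G_n|\tilde\chi-\chi|]\ge c\rho^n$ for large $n$, a contradiction.
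\end{proof}

Call a family of random variables $Y_n\ge0$ \emph{negligible} if $\EE Y_n\le Cr^n$ for some $r<\rho$, uniformly in any parameters. By Lemma \ref{lem:growth} and H\"older's inequality, a weighted geometric mean of a negligible family and of variables $Z_n(\eta)^p$ is negligible. In particular, $\dd$ may be replaced by any positive power of $\dd$ in the next statement.

\begin{proposition}\label{prop:forget}
For some $\epsilon_1>0$, the following families are negligible:
\begin{itemize}
\item[(a)] $\big(Z_n(\eta)Z_n(\eta')\,\dd(\eta_n,\eta_n')\big)^{p/2}$, for all $\eta,\eta'$;
\item[(b)] $(Z_n^\circ+Z_n(\eta'))^p\,\dd(\eta_n^\circ,\eta_n')$, for $\eta'=\delta_{(x,m)}$ with $|x|^2+|m|^2\le\epsilon_1n$;
\item[(c)] $G_n(\sigma)\,\dd(\sigma_n,\so_n)$, for all $\sigma$.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume that $n$ is large. For an event $E$ involving two paths and the noise, let
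\[
\mathcal Z(E)=\bE_\eta\otimes\bE_{\eta'}[\Gamma_n\Gamma_n'\one_E].
\]
Say that $E$ can be \emph{discarded} if $\mathcal Z(E)^{p/2}$ is negligible. Since $\rho>1$, \eqref{crude} shows that any event of probability at most $e^{-K_0n}$ can be discarded, for a suitable constant $K_0$. Let $a=\max(1,p/2)$. The function $\psi$ of Lemma \ref{lem:growth} satisfies $\psi(a)<\psi(p)$.

\step{Step 1: Regular paths.}
Let $o_k$ be the oscillation of $X$ on $[k,k+1]$. Let $e_k^\delta\le e_k$ be the energy of this block for the nonnegative definite kernel $\Lambda-\Lambda_\delta$. Call $(m,X)$ \emph{regular} if
\[
\sum_{k=0}^{n-1}(e_k+o_k)\le Kn,\qquad\sum_{k=0}^{n-1}e_k^\delta\le\epsilon n,\qquad|m|\le\epsilon\sqrt n .
\]
We choose $K$ large, then $\epsilon$ small, then $\delta$ small. The summands are i.i.d., and $\bE e^{se_k^\delta}\to1$ as $\delta\to0$ for each $s$. So the first two conditions fail with probability at most $e^{-K_0n}$. Failure of the third costs a factor $e^{-\epsilon^2n}$ in Lemma \ref{lem:growth}. Hence pairs that contain an irregular path can be discarded.

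\step{Step 2: The two paths meet often.}
Divide $\R^{1+d}$ into cubes of side $T$. Two cubes are neighbors if their closures meet. Call $k\in[0,n)$ \emph{exposed} if some $(l,X_l')$, $0\le l<n$, lies in a neighbor of the cube of $(k,X_k)$. Let $E_{\rm far}$ be the set of regular pairs with at most $\epsilon'n$ exposed integers.

Split $\Lambda$ as $\Lambda_\delta+(\Lambda-\Lambda_\delta)$. If $k$ is not exposed, $|k-l|<T$ and $o_k,o_l'\le T/4$, then the two blocks are at distance at least $T/2$. Therefore, on $E_{\rm far}$,
\[
\langle M,M'\one_{[0,n]}\rangle\le C\epsilon n+Cn\|\Lambda_\delta\|_\infty\big(\epsilon'+e^{-T}+K/T\big)+Cn\sup_{|x|\ge T/2}\Lambda_\delta(x).
\]
By Hypothesis \ref{H2}(ii), this is at most $C\epsilon n$ if $\epsilon'$ is small and $T$ is large. Here $C$ does not depend on $\epsilon$.

Color the cubes red or blue by independent fair coins. Let $\mathsf B$ be the set of regular paths whose points $(l,X_l')$ all lie in blue cubes. Let $\mathsf R$ be the set of regular paths for which at most $\epsilon'n$ of the points $(k,X_k)$ lie in a cube with a blue neighbor. Then $\mathsf R\times\mathsf B\subset E_{\rm far}$.

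Conversely, a pair in $E_{\rm far}$ belongs to $\mathsf R\times\mathsf B$ if the cubes of $X'$ are blue and all other neighbors of the cubes of $X$ are red. This prescribes at most $C(1+Kn/T)\le\epsilon n$ colors. So $\mathcal Z(E_{\rm far})$ is at most $2^{\epsilon n}$ times the average over colorings of $Z_{\mathsf R}Z_{\mathsf B}$, where $Z_{\mathsf R}=\bE_\eta[\Gamma_n\one_{\mathsf R}]$ and $Z_{\mathsf B}=\bE_{\eta'}[\Gamma_n\one_{\mathsf B}]$.

Fix the coloring and let $\xi'$ be an independent copy of $\xi$. By Gaussian integration by parts and the covariance bound above,
\[
\frac d{d\kappa}\log\EE\big[Z_{\mathsf R}(\xi)^a\,Z_{\mathsf B}(\kappa\xi+\sqrt{1-\kappa^2}\,\xi')^a\big]\le a^2C\epsilon n .
\]
Integrating over $\kappa\in[0,1]$, and using Minkowski's inequality and Lemma \ref{lem:growth}, we get
\[
\|\mathcal Z(E_{\rm far})\|_a\le Ce^{n(2\psi(a)+C\epsilon)}.
\]
For small $\epsilon$ we have $2\psi(a)+C\epsilon<2\psi(p)$, so $E_{\rm far}$ can be discarded.

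Let $D_k=X_k'-X_k$. If $k$ is exposed, then $|D_k|+|D_{k+1}|\le C(T+o_k+\sum_{|j-k|\le2T}o_j')$. For a regular pair these bounds sum to at most $CTKn$. Put $n'=\lfloor(1-\epsilon'/4)n\rfloor$. We conclude that, for a constant $R$, every regular pair outside $E_{\rm far}$ has at least $\epsilon'n/3$ indices $k<n'$ with $|D_k|+|D_{k+1}|\le R$.

\step{Step 3: Exchanging the paths.}
Describe a path by its positions at integer times and the standard bridges between them. Let $S_k$ exchange, between the two paths, the positions at times $j\ge k+1$ and the bridges on $[j,j+1]$ for $j\ge k+1$. The maps $S_k$, $0\le k<n'$, are commuting involutions. They preserve the product of Lebesgue measure on the positions and the laws of the bridges. Each of them exchanges the two paths on $[n',n]$.

Within an orbit of the group that they generate, block $k$ takes at most four forms: each starting point, with its bridge, can be joined to either endpoint. Let $e_k^*$ and $N_k$ be the sums of $e_k$ and of $|\xi(m^k\one_{[0,n]})|$ over these four forms. Put $e_{-1}^*=|m|^2+|m'|^2$. Given the paths, $\sum N_k$ is a maximum of $16^n$ Gaussian variables with variance at most $C\sum e_k^*$. By \eqref{energy}, the expectation of $\exp\sum_{k\ge0}(e_k^*+N_k)$ is at most $e^{Cn}$. So the event that this sum exceeds $K'n$ can be discarded if $K'$ is large.

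Label an orbit by $\varepsilon\in\{\pm1\}^{n'}$, where $\varepsilon_k=-1$ means that $S_k$ is applied. The conditional law of $\nu_n^\eta\otimes\nu_n^{\eta'}$ on the orbit is proportional to $\exp\sum_{-1\le k\le l<n}I_{kl}(\varepsilon)$. For $k<l$, the term $I_{kl}$ is the sum over both paths of $2\mathcal A_n(m^k,m^l)$. The term $I_{kk}$ contains $\mathcal A_n(m^k,m^k)$, the noise on block $k$ and the Gaussian transition densities. Up to a factor that is constant on the orbit, these densities equal $e^{D_k\cdot D_{k+1}/2}$.

Each $I_{kl}$ is symmetric in the two paths, so it depends only on the $\varepsilon_j$ with $k\le j\le l$. By \eqref{pair},
\[
|I_{kl}|\le Ce^{k-l}(e_k^*+e_l^*)\quad(k<l),\qquad|I_{kk}|\le Ce_k^*+N_k+|D_k||D_{k+1}|\quad(k\ge0).
\]
Let $E$ be the union of all the discarded events. For a pair outside $E$, Lemma \ref{lem:parity} applies and shows that the conditional mean of $\prod_k\varepsilon_k$ is at most $2e^{-cn}$ in absolute value.

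For a set $O$ of paths on $[n',n]$, the function $\one_O(X)-\one_O(X')$ changes sign under every $S_k$. Hence the restrictions of $\nu_n^\eta$ and $\nu_n^{\eta'}$ to $[n',n]$ are within $2e^{-cn}+\nu_n^\eta\otimes\nu_n^{\eta'}(E)$ in total variation. Two regular paths that agree on $[n',n]$ have the same endpoint, and $|m_n-m_n'|\le C\sqrt n\,e^{n'-n}$. Therefore
\[
Z_n(\eta)Z_n(\eta')\,\dd(\eta_n,\eta_n')\le Ce^{-cn}Z_n(\eta)Z_n(\eta')+3\mathcal Z(E),
\]
which proves (a).

\step{Step 4: Proof of (b) and (c).}
Let $Z_+$ and $Z_-$ be the larger and the smaller of $Z_n^\circ$ and $Z_n(\eta')$. By Lemma \ref{lem:start}(a), $Z_+^2\le e^{\epsilon n}Z_+Z_-+Z_+\hat Z$. With $\epsilon$ small, (a) now gives (b).

For (c), let $\eta'=\delta_{(0,\zeta)}$. The expectation of $G_n(\sigma)$ over $B$ is $Z_n(\eta')Z_n(\eta)^{p-1}$. If $|\zeta|^2>\epsilon_1n$, this is negligible by Lemma \ref{lem:growth}. Otherwise
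\[
\dd(\sigma_n,\so_n)\le e^{-n}\sqrt{\epsilon_1n}+\dd(\eta_n,\eta_n')+\dd(\eta_n',\eta_n^\circ).
\]
The right side does not depend on $B$, and we apply (a), (b) and H\"older's inequality.
\end{proof}

We finish with the three lemmas. Of the results in this section, they use only Theorem \ref{thm:shape}.

\begin{lemma}\label{lem:growth}
Let $\psi(a)=L^*(a,a\vartheta)/a-|\vartheta|^2/2$ for $a>1$, and $\psi(1)=0$. Then $0\le\psi(a)<\psi(p)$ for $1\le a<p$, so that $\rho=e^{p\psi(p)}>1$. Moreover $\EE(Z_n^\circ)^p=\rho^{n+o(n)}$, and for $1\le a\le p$ and $\epsilon>0$,
\[
\|Z_n(\delta_{(x,m)})\|_a\le C_\epsilon\exp\big(n(\psi(a)+\epsilon)-|m|^2\big),\qquad n\ge1 .
\]
\end{lemma}

\begin{proof}
Let $\bar Z_n=\bE_0\cE(m^X)$, with $X$ on $[0,n]$. Choose an initial condition for which the integer translates of $g$ sum to $1$. Then $\bar Z_n=\sum_{x\in\mathbb Z^d}U(n,x)$. Its norm lies between the largest of the norms of the terms and their sum. By \eqref{rep}, \eqref{gauss} and Theorem \ref{thm:shape}, $\|\bar Z_n\|_a=e^{n\psi(a)+o(n)}$. In particular $a\psi(a)$ is convex and nonnegative. For the first assertion it is thus enough to show that $\psi(p)>0$.

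Let $f(s)=\one_{[0,n]}(s)\,p_{R^2}(\cdot-\vartheta s)$ and $b_R=\Lambda_{2R^2}(0)$, so that $\|f\|^2=\lambda^2nb_R$. For $|y|\le2R$ we have $\Lambda_{R^2}(y)\ge c\Lambda_{R^2/2}(0)\ge cb_R$. Take $R\ge|\vartheta|$. The event $\sup_{s\le n}|X_s-\vartheta s|\le R$ has probability at least $ce^{-Cn/R^2}$, and on it $\langle f,m^X\rangle\ge cnb_R$. For $\kappa>0$, H\"older's inequality gives
\[
\bE_0e^{\kappa\langle f,m^X\rangle}=\EE[\bar Z_n\cE(\kappa f)]\le\|\bar Z_n\|_p\,e^{\kappa^2\|f\|^2/(2(p-1))}.
\]
Optimizing in $\kappa$, we find constants independent of $p$ and $R$ such that
\begin{equation}\label{pos}
\psi(p)\ge c(p-1)R^{-d}\int_{|y|\le R}\Lambda(y)dy-CR^{-2}.
\end{equation}
By Hypothesis \ref{H2}(iii), this is positive for some $R$.

For the upper bound we may take $x=0$. Factor $\cE(m\one_{[0,n]})$ out of $Z_n$ and apply the Cameron--Martin formula:
\[
\|Z_n(\delta_{(0,m)})\|_a=e^{\frac{a-1}2\|m\one_{[0,n]}\|^2}\Big\|\bE_0\Big[\cE(m^X\one_{[0,n]})\,e^{(a-1)\langle m,m^X\one_{[0,n]}\rangle}\frac{w(m_n)}{w(m)}\Big]\Big\|_a .
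\]
By \eqref{pair}, this is at most $e^{-|m|^2}\|\bE_0[\cE(m^X\one_{[0,n]})e^\Xi]\|_a$, where $\Xi=C\sum_{k=0}^{n-1}(e^{-k}+e^{k-n})e_k$. All exponential moments of $\Xi$ are bounded in $n$, so the event $\Xi>\epsilon n/2$ contributes $O(1)$. The rest is at most $e^{\epsilon n/2}\|\bar Z_n\|_a$, because $\bE_0\cE(m^X\one_{[0,n]})$ is a conditional expectation of $\bar Z_n$.

Finally, for a fixed path, $\|\cE(m^X\one_{(n,\infty)})\|_p\le w(m_n)$. Minkowski's inequality, conditionally on the noise up to time $n$, gives $\|\bar Z_n\|_p\le\|Z_n^\circ\|_p$.
\end{proof}

\begin{lemma}\label{lem:start}
Let $\epsilon>0$.
\begin{itemize}
\item[(a)] There is $\epsilon_1>0$ with the following property. If $|x|^2+|m|^2\le\epsilon_1n$, then each of $Z_n^\circ$ and $Z_n(\delta_{(x,m)})$ is at most $e^{\epsilon n}$ times the other, plus a variable $\hat Z$ with $\|\hat Z\|_p\le C$.
\item[(b)] For $\sigma\in\cS_{K,1/2}$ and any random variable $0\le Y\le2$,
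\[
\EE[G_n(\so)Y]\le e^{\epsilon n}\,\EE[G_n(\sigma)Y]+C_{K,\epsilon}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $X$ started at $0$, let $X^x_s=X_s+(1-s)_+x$. Then $Z_n(\delta_{(x,m)})=\bE_0[\Gamma_n(0,X)R_{x,m}]$, where
\[
R_{x,m}=\frac{\Gamma_n(m,X^x)}{\Gamma_n(0,X)}\,e^{x\cdot(X_1-\vartheta)-|x|^2/2}.
\]
Let $f=m+m^{X^x}-m^X$. The logarithm of the quotient is $\xi(f\one_{[0,n]})+\mathcal A_n(f,f+2m^X)-8p|m|^2$. Only the first block of the path has changed, so $|f|^2\le C(|m|^2+e_0(X)+e_0(X^x))$. By \eqref{energy} and \eqref{pair}, for every real $s$ and all $n$,
\[
\EE\,\bE_0R_{x,m}^s\le\exp\big(C_s(1+|x|^2+|m|^2)\big).
\]
Given $K_0$, take $|s|$ large and then $\epsilon_1$ small. The event $E=\{|\log R_{x,m}|>\epsilon n\}$ then has probability at most $Ce^{-K_0n}$. By \eqref{crude}, part (a) holds with $\hat Z=\bE_0[\Gamma_n(0,X)(1+R_{x,m})\one_E]$.

For (b), apply (a) with $\epsilon'=\epsilon/(2p)$ and average over $\eta$ conditioned on $|x|+|m|\le K$. For large $n$ this gives $Z_n^\circ\le2e^{\epsilon'n}Z_n(\eta)+\hat Z$ with $\|\hat Z\|_p\le C$. So $G_n(\so)\le e^{\epsilon n}G_n(\sigma)$, unless $Z_n^\circ\le2\hat Z$ or $R_{0,\zeta}(B)<e^{-\epsilon'n}$. The integral of $G_n(\so)$ over the first event is at most $\EE(2\hat Z)^p$. The integral over the second is bounded because $\|G_n(\so)\|_2\le e^{Cn}$.
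\end{proof}

\begin{lemma}\label{lem:parity}
Let $n'\le n$, and let $(\varepsilon_j)_{0\le j<n'}\in\{\pm1\}^{n'}$ have law proportional to $\exp\sum_{-1\le k\le l<n}I_{kl}$. Assume that $I_{kl}$ depends only on the $\varepsilon_j$ with $k\le j\le l$, and that $|I_{kl}|\le J_{kl}$. Suppose that $\sum_{k<l}J_{kl}e^{(l-k)/2}\le Kn$, and that $J_{jj}\le K$ for at least $n/K$ indices $0\le j<n'$. Then $|\EE\prod_j\varepsilon_j|\le2e^{-cn}$, where $c>0$ depends only on $K$.
\end{lemma}

\begin{proof}
We use a random-cluster expansion, as in \cite{ES}. Write $e^{I_{kl}+J_{kl}}=1+(e^{I_{kl}+J_{kl}}-1)$, and call the interval $[k,l]$ open if the second term is chosen. Given the open intervals, a spin that none of them covers is uniform and independent of the others. So $|\EE\prod_j\varepsilon_j|$ is at most the probability that every site is covered. Given the spins, the intervals are open independently, with probabilities at most $1-e^{-2J_{kl}}$. We may therefore assume that they are independent with exactly these probabilities.

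We have $\sum_{k<l}(l-k+1)J_{kl}\le2Kn$. Hence at least $n/(2K)$ sites $j$ satisfy $\sum_{k\le j\le l}J_{kl}\le K_1$, where $K_1=K+4K^2$. Call them good. Let $\mathcal N$ be the sum of $l-k+1$ over the open intervals with $l-k>L$. Then $\EE e^{\mathcal N/4}\le\exp(3Ke^{-L/4}n)$. For a large integer $L$, this gives $\PP(\mathcal N>n/(4K))\le e^{-n/(32K)}$.

Otherwise the long intervals leave uncovered at least $n/(4K(L+1))$ good sites at mutual distances greater than $L$. These sites escape the short intervals independently, each with probability at least $e^{-2K_1}$.
\end{proof}

\begin{remark}
By \eqref{pos} with $\vartheta=0$, $L_p(0)/p\to\infty$ as $p\to\infty$. Since $L_p(v)\ge L_p(0)/2-p|v|^2$, it follows that $\partial_pL_p(v)$ increases to $\infty$. Thus \eqref{tail} and Theorem \ref{thm:peak} cover every height $a>\lim_{p\downarrow1}\partial_pL_p(v)$.
\end{remark}

\begin{thebibliography}{99}

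\bibitem{AN} W. Arendt and N. Nikolski. Vector-valued holomorphic functions revisited. \emph{Math. Z.} 234 (2000).

\bibitem{Bra} M. Bramson. Convergence of solutions of the Kolmogorov equation to travelling waves. \emph{Mem. Amer. Math. Soc.} 44 (1983).

\bibitem{Bre} L. Breiman. \emph{Probability}. Addison-Wesley, 1968.

\bibitem{BM} D. Buraczewski and S. Mentemeier. Precise large deviation results for products of random matrices. arXiv:1405.6505.

\bibitem{CD} L. Chen and R. C. Dalang. Moments and growth indices for the nonlinear stochastic heat equation with rough initial conditions. \emph{Ann. Probab.} 43 (2015).

\bibitem{CK} D. Conus and D. Khoshnevisan. On the existence and position of the farthest peaks of a family of stochastic heat and wave equations. \emph{Probab. Theory Related Fields} 152 (2012).

\bibitem{DT} S. Das and L.-C. Tsai. Fractional moments of the stochastic heat equation. arXiv:1910.09271.

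\bibitem{ES} R. G. Edwards and A. D. Sokal. Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm. \emph{Phys. Rev. D} 38 (1988).

\bibitem{GL} P. Ghosal and Y. Lin. Lyapunov exponents of the SHE for general initial data. arXiv:2007.06505.

\bibitem{GRZ} Y. Gu, L. Ryzhik and O. Zeitouni. The Edwards--Wilkinson limit of the random heat equation in dimensions three and higher. \emph{Comm. Math. Phys.} 363 (2018).

\bibitem{GLP} Y. Guivarc'h and \'E. Le Page. Spectral gap properties for linear random walks and Pareto's asymptotics for affine stochastic recursions. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 52 (2016).

\bibitem{HH} H. Hennion and L. Herv\'e. \emph{Limit Theorems for Markov Chains and Stochastic Properties of Dynamical Systems by Quasi-Compactness}. Lecture Notes in Math. 1766, Springer, 2001.

\bibitem{HHN} Y. Hu, J. Huang and D. Nualart. On the intermittency front of stochastic heat equation driven by colored noises. arXiv:1506.04670.

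\bibitem{HHNT} Y. Hu, J. Huang, D. Nualart and S. Tindel. Stochastic heat equations with general multiplicative Gaussian noises: H\"older continuity and intermittency. \emph{Electron. J. Probab.} 20 (2015).

\bibitem{HLN1} J. Huang, K. L\^e and D. Nualart. Large time asymptotics for the parabolic Anderson model driven by spatially correlated noise. arXiv:1509.00897.

\bibitem{HLN2} J. Huang, K. L\^e and D. Nualart. Large time asymptotics for the parabolic Anderson model driven by space and time correlated noise. arXiv:1607.00682.

\bibitem{Iof} D. Ioffe. Multidimensional random polymers: a renewal approach. arXiv:1412.0229.

\bibitem{Kah} J.-P. Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} 9 (1985).

\bibitem{MV} C. Mukherjee and S. R. S. Varadhan. Identification of the polaron measure I: fixed coupling regime and the central limit theorem for large times. arXiv:1802.05696.

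\bibitem{Nus} R. D. Nussbaum. The radius of the essential spectrum. \emph{Duke Math. J.} 37 (1970).

\end{thebibliography}

\end{document}
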